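\documentclass[a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\def\R{{\mathbb R}}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\cD{\mathcal D}
\def\cI{\mathcal I}
\def\cP{\mathcal P}
\def\cK{\mathcal K}
\def\cZ{\mathcal Z}
\def\cU{\mathcal U}
\def\cA{\mathcal A}
\def\cR{\mathcal R}
\def\rad{{\rm rad}}
\def\inn{{\rm in}}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Adiabatic theory for planar Navier--Stokes flows]
{Adiabatic theory for planar Navier--Stokes flows on the viscous time scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

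\begin{abstract}
We determine the vanishing viscosity limit of the two-dimensional Navier--Stokes equations on time intervals of length $1/\nu$, for vortices without any symmetry. The fluid fills a domain with free-slip walls and starts near a single-cell Euler flow that is stable in the sense of Arnold. We show that it drifts through a family of steady Euler flows, selected by a nonlinear and nonlocal diffusion across streamlines. We solve this averaged equation locally in time and prove that it describes the vorticity up to an error of the optimal order $\nu$. Near the principal mode of the domain, the convergence is uniform for all positive times.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $D\subset\R^2$ be a smooth, bounded and simply connected domain, rescaled to have area $\pi$. We write $G$ for the inverse of $-\Delta$ with Dirichlet conditions, and $\{f,g\}=\partial_2f\,\partial_1g-\partial_1f\,\partial_2g$. The vorticity of an incompressible fluid with viscosity $\nu>0$ and free-slip walls satisfies
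\begin{equation}\label{eq:NS0}
\partial_\tau\omega+\{G\omega,\omega\}=\nu\Delta\omega,\qquad \omega|_{\partial D}=0 .
\end{equation}
On bounded intervals of $\tau$, solutions converge to solutions of Euler's equation as $\nu\to0$, see \cite{Li,Bar}. Viscosity needs a time of order $1/\nu$ to change a smooth flow appreciably, and this is far beyond the reach of those estimates. In the \emph{slow time} $t=\nu\tau$, equation \eqref{eq:NS0} reads
\begin{equation}\label{eq:NS}
\partial_t\omega^\nu+\frac1\nu\{G\omega^\nu,\omega^\nu\}=\Delta\omega^\nu,\qquad \omega^\nu|_{\partial D}=0,\qquad\omega^\nu|_{t=0}=\omega^\inn .
\end{equation}
We ask for the limit of $\omega^\nu(t)$ at fixed $t>0$, when $\omega^\inn$ is close to a stable steady Euler flow.

For shear flows, radial vortices and eigenfunctions of the Laplacian, the heat flow preserves steadiness and is therefore the candidate for the limit. There is a rich stability theory around such flows, see e.g. \cite{BMV,LX,GS1}. In general, however, the heat flow leaves the set of steady states at once. One then expects the fast transport to average the viscous term along streamlines. This picture goes back to Batchelor \cite{Bat} for steady flows and to Rhines and Young \cite{RY} for passive scalars, and it has a counterpart in the Grad--Hogan theory of resistive plasmas \cite{GH}. For a passive scalar it is a theorem \cite{FW}. In \eqref{eq:NS}, the streamlines are determined by the quantity that is being averaged, and the nonlinearity has size $1/\nu$. As far as we know, it has remained open whether the averaged description is correct in this case, and even whether the averaged equation has solutions.

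We treat this question as a problem in nonlinear adiabatic theory, following the scheme that Sparber \cite{Sp} used for weakly nonlinear Schr\"odinger equations (see also \cite{CMS}, and \cite{GG,BS} for later developments). The scheme has two steps. First, one expands in the small parameter. A solvability condition gives the slow dynamics, and a partial inverse of the fast operator gives a corrector. Second, one measures the error by a quantity on which the fast operator has no effect, so that the singular factor never enters Gronwall's lemma.

To state the result, we call $\sigma\in C^2(\overline D)$ a \emph{cell} if it has the following properties: $\sigma|_{\partial D}=0$; the stream function $\psi=G\sigma$ has exactly one critical point in $\overline D$, a nondegenerate maximum; and $\sigma=F(\psi)$ with $F\in C^1([0,\max\psi])$ and $F'>0$. Every cell is a steady Euler flow. Let $P_\sigma$ be the orthogonal projection in $L^2(D)$ onto the functions of $\psi$, that is, the time average along streamlines. A cell is \emph{stable} if it satisfies Arnold's criterion \cite{Ar} for isovortical variations:
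\begin{equation}\label{eq:Q}
Q(e):=\int_D\Big(\frac{e^2}{F'(\psi)}-e\,Ge\Big)dx>0\qquad\text{whenever } P_\sigma e=0,\ e\neq0 .
\end{equation}
The \emph{averaged equation} is
\begin{equation}\label{eq:av}
\sigma(t)\ \text{is a cell},\qquad P_{\sigma(t)}\big(\partial_t\sigma-\Delta\sigma\big)=0 .
\end{equation}
We call a solution \emph{regular} if its values are stable cells and it has the finite smoothness specified in Definition \ref{def:reg}. Throughout, $\|\cdot\|$ is the $L^2$ norm, and $\varphi_1>0$ is the normalized first Dirichlet eigenfunction of $D$, with eigenvalue $\lambda_1$.

\begin{theorem}\label{thm:main}
{\rm(i)} Let $\sigma^\inn\in C^\infty(\overline D)$ be a stable cell with $F''(0)=0$. Then there are $T>0$ and a unique regular solution of \eqref{eq:av} on $[0,T]$ with $\sigma(0)=\sigma^\inn$.

{\rm(ii)} Let $\sigma$ be a regular solution on any compact interval $[0,T]$, and let $M>0$. There is $C>0$ such that for all $0<\nu\le1$ and all $\omega^\inn$ with $\|\omega^\inn\|_{L^\infty}\le M$, the solution of \eqref{eq:NS} satisfies
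\[
\sup_{0\le t\le T}\|\omega^\nu(t)-\sigma(t)\|+\Big(\int_0^T\|\nabla(\omega^\nu-\sigma)\|^2dt\Big)^{1/2}\le C\big(\|\omega^\inn-\sigma(0)\|+\nu\big).
\]

{\rm(iii)} If $D$ is not a disk and $\sigma(0)$ is not a multiple of $\varphi_1$, then the left hand side is also bounded below by $c\nu$, with $c>0$ independent of $\nu$ and $\omega^\inn$.
\end{theorem}

The condition $F''(0)=0$ is the usual parabolic compatibility condition, and every regular solution satisfies it. Examples are plentiful. Suppose that $\partial D$ has positive curvature, and let $\psi>0$ solve $-\Delta\psi=F(\psi)$, $\psi|_{\partial D}=0$, with $F(s)=\mu\tanh s$ and any $\mu>\lambda_1$. Since $F'(\psi)<F(\psi)/\psi$, the operator $-\Delta-F'(\psi)$ is positive, and so is $Q$. By \cite{CC}, positive solutions with $-\Delta-F'(\psi)\ge0$ in such a domain have a single, nondegenerate critical point. Hence $F(\psi)$ is a stable cell.

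The result of \cite{CC} also shows that $\varphi_1$ is a cell in these domains. Whenever $\varphi_1$ is a cell it is stable, because then $Q\ge0$ vanishes only on the multiples of $\varphi_1$. The cells near $\varphi_1$ constructed in Proposition \ref{prop:manifold} form an infinite-dimensional manifold, on which we obtain a statement for all times.

\begin{corollary}\label{cor:global}
Assume that $\varphi_1$ is a cell. There is a neighborhood of $\varphi_1$ in this manifold, for the $C^{7/2}$ norm of the rearranged vorticity, with the following property. Every $\sigma^\inn$ in it with $F''(0)=0$ generates a regular solution $\sigma$ on $[0,\infty)$. If the initial data of \eqref{eq:NS} are bounded in $L^\infty$ and converge to $\sigma^\inn$ in $L^2$, then
\[
\lim_{\nu\to0}\ \sup_{t\ge0}\|\omega^\nu(t)-\sigma(t)\|=0 .
\]
\end{corollary}

Compared with \cite{Sp}, the kernel of the fast operator is now infinite-dimensional. The solvability condition is therefore a parabolic equation rather than an ordinary differential equation for a phase. Moreover, we insert the corrector into the energy rather than into the ansatz. For this reason the initial data need no preparation beyond closeness in $L^2$.

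The closest results on the Navier--Stokes equations that we know are those of Gallay and \v Sver\'ak \cite{GS1,GS2} and of Dolce and Gallay \cite{DG}, from which we take the use of Arnold's functional in the presence of viscosity. The papers \cite{GS2,DG} follow vortex rings and dipoles for long times, in a regime where the cores are small and nearly circular. Here the streamlines need not be close to circles, and we reach the full viscous time. Our use of additional Casimirs to handle the constraint in \eqref{eq:Q} is in the spirit of \cite{WG,Lin}. Choffrut and \v Sver\'ak \cite{CS} parametrized steady flows without stagnation points by their vorticity distribution, using the Nash--Moser theorem. We need such a parametrization across the center of the cell, and obtain it from the ordinary implicit function theorem by taking the streamlines as unknowns. This device has been used in the analytic category in \cite{Da}.

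Section \ref{sec:formal} contains the formal expansion. In Section \ref{sec:frame} we solve the averaged equation and construct the corrector. Section \ref{sec:stab} gives the stability estimate. The lower bound and Corollary \ref{cor:global} are proved in Section \ref{sec:ext}.

\section{Formal construction of the slow dynamics}\label{sec:formal}

We insert $\omega^\nu\sim\sigma+\nu\omega_1+\dots$ into \eqref{eq:NS}. At order $\nu^{-1}$ we find $\{G\sigma,\sigma\}=0$, which holds if $\sigma(t)$ is a cell. Write
\[
G\sigma=S(t,\sigma),\qquad S(t,\cdot)=F(t,\cdot)^{-1},\qquad Le:=S'(t,\sigma)e-Ge,
\]
where a prime denotes the derivative in the second variable. Then $Q(e)=\int eLe$, and the linearized transport term factorizes:
\begin{equation}\label{eq:lin}
\{G\sigma,e\}+\{Ge,\sigma\}=\{\sigma,Le\}.
\end{equation}
The terms of order one thus give
\begin{equation}\label{eq:order1}
\{\sigma,L\omega_1\}=r,\qquad r:=\Delta\sigma-\partial_t\sigma .
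\end{equation}
The operator $\{\sigma,\cdot\}$ is skew-symmetric, and its kernel consists of the functions of $\sigma$. The solvability condition is therefore $P_\sigma r=0$, which is \eqref{eq:av}. When it holds, integration along streamlines produces $\xi$ with
\begin{equation}\label{eq:xi}
\partial_t\sigma+\{\xi,\sigma\}=\Delta\sigma .
\end{equation}
One may view $\xi$ as the stream function of a slow secondary flow that keeps $\sigma$ steady. Equation \eqref{eq:order1} now says that $L\omega_1+\xi$ is a function of $\sigma$.

This suggests how to measure the error $\eta=\omega^\nu-\sigma$. Up to terms of order $\nu^2$ and linearized Casimirs $\nu\int g(\sigma)\eta$, we have
\begin{equation}\label{eq:heur}
\tfrac12Q(\eta-\nu\omega_1)\simeq\tfrac12Q(\eta)+\nu\int_D\xi\eta\,dx .
\end{equation}
In Section \ref{sec:stab} we use a nonlinear version of the right hand side.

\begin{remark}
Let $\Omega(t,\cdot)$ be the symmetric decreasing rearrangement of $\sigma(t)$, defined on the unit disk. We shall see that \eqref{eq:av} amounts to $\partial_t\Omega=\dv(\kappa\nabla\Omega)$. In geometric terms,
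\[
\kappa(t,y)=\frac1{4\pi A}\oint|\nabla\psi|\,d\ell\,\oint\frac{d\ell}{|\nabla\psi|},
\]
where the integrals run over the streamline that encloses the area $A=\pi|y|^2$. By the isoperimetric inequality $\kappa\ge1$, with equality only on circular streamlines.
\end{remark}

\section{A mathematical framework for the averaged equation}\label{sec:frame}

\subsection{Charts}
Let $B$ be the unit disk. We write $\|\cdot\|_l$ for the norm of the H\"older space $C^l=C^l(\overline B)$, and $\cP^l$ for the parabolic space $C^{l,l/2}([0,T]\times\overline B)$ of \cite{LSU}. The subscript ``rad'' indicates radial functions. Identifying $\R^2$ with $\mathbb C$, set
\begin{gather*}
\langle f\rangle(y)=\frac1{2\pi}\int_0^{2\pi}f(e^{is}y)\,ds,\qquad \partial_\theta^{-1}f(y)=\frac1{2\pi}\int_0^{2\pi}sf(e^{is}y)\,ds,\\
\cI f(y)=\int_0^1sf(sy)\,ds .
\end{gather*}
These operators are bounded on $C^l$ and $\cP^l$. The first two are also bounded on $L^2$, $H_0^1$ and $H^{-1}$, and $\partial_\theta\partial_\theta^{-1}f=f-\langle f\rangle$. For radial $f$ we define $\cD f$ by $\nabla f=y\,\cD f$. Then
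\begin{equation}\label{eq:D}
\cD f=\cI\Delta f,\qquad y\cdot\nabla\cI f=f-2\cI f,\qquad|\cD f(y)|\le C|y|^{-1/2}\|f\|_{3/2},
\end{equation}
where the first identity requires $f\in C^2$. Let $\cZ$ be the Banach algebra with norm
\[
\|f\|_\cZ=\|f\|_{5/2}+\|y\otimes\nabla^2f\|_{3/2}.
\]

A \emph{chart} for a cell $\sigma$ is an orientation preserving diffeomorphism $\Theta:\overline B\to\overline D$ with components in $\cZ$, such that $\Omega=\sigma\circ\Theta$ and $\Psi=(G\sigma)\circ\Theta$ are radial. Then $\cD\Omega$ and $\cD\Psi$ are negative on $\overline B$, and their quotient is $F'(\psi)\circ\Theta$. With $J=\det\nabla\Theta$ and $g=\nabla\Theta^T\nabla\Theta$, the Laplacian acts on radial functions by
\begin{equation}\label{eq:Lap}
\Delta_\Theta f=J^{-1}\dv(Jg^{-1}\nabla f)=g^{ij}\big(\partial_{ij}f-\cD f\ y\cdot(\nabla\Theta)^{-1}\partial_{ij}\Theta\big).
\end{equation}
The last expression shows that $(\Theta,f)\mapsto\Delta_\Theta f$ is a smooth map from $\cZ^2\times C_\rad^{7/2}$ to $C^{3/2}$, wherever $J>0$.

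For $e\in L^2(D)$ put $\tilde e=J\,e\circ\Theta$. Then $P_\sigma e=0$ is equivalent to $\langle\tilde e\rangle=0$, and
\begin{equation}\label{eq:Qchart}
Q(e)=\int_B\tilde e\,\tilde L\tilde e\,dy,\qquad\tilde L=a-G_\Theta,\qquad a=\frac{\cD\Psi}{J\,\cD\Omega},
\end{equation}
where $G_\Theta$ is the Dirichlet inverse of $-\dv(Jg^{-1}\nabla)$. Since $G_\Theta$ is compact, stability means that $\tilde L$ is coercive on the fixed space $\{\langle\tilde e\rangle=0\}$.

\begin{lemma}\label{lem:chart}
Every smooth cell has a smooth chart with $J=1$.
\end{lemma}
\begin{proof}
The Morse lemma, continued outwards along a gradient-like flow, gives a smooth chart. Composing it with the inverse of $y\mapsto y\,(2\cI\langle J\rangle)^{1/2}$, we achieve $\langle J\rangle=1$. Now let $k=\partial_\theta^{-1}(J-1)$. The map $y\mapsto e^{ik(y)}y$ preserves circles and has Jacobian $1+\partial_\theta k=J>0$. It remains to compose with its inverse.
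\end{proof}

\begin{definition}\label{def:reg}
A family of stable cells $\sigma(t)$, $0\le t\le T$, is a \emph{regular solution} if \eqref{eq:av} holds for almost every $t$, and there are charts $\Theta(t)$ such that $\Omega\in\cP^{7/2}$ and $t\mapsto(\Theta,\Psi)$ is Lipschitz with values in $\cZ^2\times C^{7/2}$.
\end{definition}

A solution in $C^\infty([0,T]\times\overline D)$ with stable values is regular, by the Morse lemma with a parameter.

\subsection{The manifold of cells}
We fix a smooth stable cell $\sigma_*$. Let $\Theta_*$ be the chart of Lemma \ref{lem:chart}, and let $\Omega_*$, $\Psi_*$ be the corresponding radial functions.

\begin{proposition}\label{prop:manifold}
There are a ball $\cU$ around $\Omega_*$ in $C^{3/2}_\rad$ and a smooth map
\[
\cU\ni\Omega\mapsto(\Theta[\Omega],\Psi[\Omega])\in\cZ^2\times C_\rad^{7/2},
\]
with value $(\Theta_*,\Psi_*)$ at $\Omega_*$, such that $\Theta=\Theta[\Omega]$ is a diffeomorphism onto $\overline D$ with $\langle J\rangle=1$, and
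\[
\sigma[\Omega]:=\Omega\circ\Theta^{-1}\quad\text{satisfies}\quad G\sigma[\Omega]=\Psi[\Omega]\circ\Theta^{-1}.
\]
If $\Omega$ vanishes on $\partial B$ and is close to $\Omega_*$ in $C^2$, then $\sigma[\Omega]$ is a stable cell.
\end{proposition}

\begin{proof}
\emph{Step 1: division by $y$.} Let $l$ be positive and not an integer. By Taylor's formula, a function $R$ lies in $C^l$ and has vanishing derivatives of order less than $l$ at the origin if and only if
\begin{equation}\label{eq:flat}
\sup_{0<\lambda\le1}\lambda^{-l}\|R(\lambda\,\cdot)\|_{C^l(\{1/4\le|y|\le1\})}<\infty,
\end{equation}
with equivalent norms. Let $f\in C^{7/2}$ vanish at $0$ and on $\partial B$. Write its Taylor polynomial of degree three as $y\cdot p(y)$, where the polynomial vector field $p$ depends linearly on $f$. Fix $\chi\in C_c^\infty(B)$ equal to one near the origin, and put
\[
w=\chi p,\qquad R=f-y\cdot w,\qquad v=w+\frac{R}{|y|^2}\,y .
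\]
Then $R$ satisfies \eqref{eq:flat} with $l=7/2$. By the same criterion, $yR/|y|^2\in C^{5/2}$ and $y\otimes yR/|y|^2\in C^{7/2}$. Thus $f\mapsto v$ is a bounded linear map into $\cZ^2$, with $y\cdot v=f$ and $v|_{\partial B}=0$.

\emph{Step 2: the equations.} For small $f$, the map $\Theta=\Theta_*\circ({\rm id}+v)$ is a diffeomorphism onto $\overline D$, and it depends smoothly on $f$ in $\cZ^2$. The image of the circle through $y$ encloses the area
\[
\pi\big\langle(y+v)\times\partial_\theta(y+v)\big\rangle=\pi|y|^2+\pi\langle2f+v\times\partial_\theta v\rangle .
\]
We therefore look for $f$ as above and for $\Psi\in C_\rad^{7/2}$, vanishing on $\partial B$, such that
\begin{equation}\label{eq:system}
\Delta_\Theta\Psi+\Omega=0,\qquad\langle2f+v\times\partial_\theta v\rangle=0 .
\end{equation}
By \eqref{eq:Lap}, the first expression is a smooth map into $C^{3/2}$. For the second one, an integration by parts in $\theta$ gives
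\[
\langle v\times\partial_\theta v\rangle=\Big\langle w\times\partial_\theta w+2R\,\frac{y\times\partial_\theta w}{|y|^2}+\frac{R^2}{|y|^2}\Big\rangle .
\]
Here $w$ is smooth and $\partial_\theta w=y_1\partial_2w-y_2\partial_1w$. By \eqref{eq:flat}, the right hand side is a bounded quadratic map of $f$ into $C^{7/2}$. Hence the second expression in \eqref{eq:system} is a smooth map into the functions in $C^{7/2}_\rad$ that vanish at $0$ and on $\partial B$.

\emph{Step 3: the linearization.} Write $\Delta_*=\Delta_{\Theta_*}$ and $q=\cD\Omega_*/\cD\Psi_*>0$. The derivative of \eqref{eq:system} with respect to $(f,\Psi)$, at $(0,\Psi_*)$ and $\Omega=\Omega_*$, is
\[
(f,\dot\Psi)\mapsto\big(\Delta_*\phi-f\,\cD\Omega_*,\ 2\langle f\rangle\big),\qquad\phi:=\dot\Psi-f\,\cD\Psi_* .
\]
It takes the value $(e_1,e_2)$ exactly when $\dot\Psi=\langle\phi\rangle+\frac12e_2\cD\Psi_*$ and
\begin{equation}\label{eq:phi}
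\Delta_*\phi+q\,(\phi-\langle\phi\rangle)=e_1+\tfrac12e_2\cD\Omega_*,\qquad\phi|_{\partial B}=0 .
\end{equation}
The function $f=(\dot\Psi-\phi)/\cD\Psi_*$ then vanishes at $0$ and on $\partial B$, as required. By Schauder theory, \eqref{eq:phi} is a Fredholm problem of index zero from $C^{7/2}$ to $C^{3/2}$. If $\phi$ lies in its kernel, then $e=q(\phi-\langle\phi\rangle)$ satisfies $\langle e\rangle=0$ and $G_{\Theta_*}e=\phi$. Thus $\tilde Le=-\langle\phi\rangle$ and $\int e\tilde Le=0$. Stability gives $e=0$, and so $\phi=0$.

The implicit function theorem now provides the map. If $\Omega$ is close to $\Omega_*$ in $C^2$, then $\cD\Omega$ and $\cD\Psi$ are negative, and the operator in \eqref{eq:Qchart} is close in norm to that of $\sigma_*$. This proves the last assertion.
\end{proof}

We shrink $\cU$ so that the first two derivatives of all maps considered are bounded on it. The system \eqref{eq:system} is invariant under $(f,\Psi,\Omega)\mapsto(f,c\Psi,c\Omega)$. By local uniqueness we may therefore extend the map to the cone generated by $\cU$, with $\Theta[c\Omega]=\Theta[\Omega]$ and $\Psi[c\Omega]=c\Psi[\Omega]$ for $c>0$.

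\subsection{Solving the averaged equation}
Define
\[
\kappa[\Omega]=-\frac{\cI\Omega}{\cD\Psi[\Omega]},\qquad\kappa_*=\kappa[\Omega_*],\qquad\cK[\Omega]=\big(\kappa[\Omega]-\kappa_*,\ y\cdot\nabla(\kappa[\Omega]-\kappa_*)\big).
\]
The function $\kappa_*$ is smooth and positive. By \eqref{eq:D}, both components of $\cK$ are smooth maps from $\cU$ to $C^{3/2}_\rad$. They are homogeneous of degree zero.

Let $\Omega\in\cP^{7/2}$, and suppose that $\sigma(t)=\sigma[\Omega(t)]$ is a family of cells. Let $B_\rho$ be the disk of radius $\rho$. The set $\Theta(B_\rho)$ has constant area, and $\sigma$ is constant along its boundary. Since $\langle J\rangle=1$, it follows that
\[
\int_{\Theta(B_\rho)}\partial_t\sigma\,dx=\int_{B_\rho}\partial_t\Omega\,dy .
\]
Moreover, the divergence theorem gives
\[
\int_{\Theta(B_\rho)}\Delta\sigma\,dx=F'\oint\partial_n\psi\,d\ell=-\frac{\cD\Omega}{\cD\Psi}\,2\pi\rho^2\,\cI\Omega=\int_{B_\rho}\dv(\kappa[\Omega]\nabla\Omega)\,dy,
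\]
where the radial functions in the middle are evaluated at $|y|=\rho$. Hence \eqref{eq:av} is equivalent to
\begin{equation}\label{eq:rad}
\partial_t\Omega=\dv(\kappa[\Omega]\nabla\Omega),\qquad\Omega|_{\partial B}=0 .
\end{equation}
The right hand side is the streamline average of
\begin{equation}\label{eq:Dsigma}
\Delta\sigma=F''(\psi)|\nabla\psi|^2-F'(\psi)\sigma .
\end{equation}
In particular, it vanishes on $\partial B$ if and only if $F''(0)=0$.

\begin{proposition}\label{prop:exist}
There are $\delta_0,t_0,K>0$ with the following property. Let $\Omega^\inn$ be radial, with
\begin{equation}\label{eq:data}
\begin{gathered}
\|\Omega^\inn-\Omega_*\|_{7/2}\le1,\qquad\|\Omega^\inn-\Omega_*\|_{3/2}\le\delta_0,\\
\Omega^\inn=\dv(\kappa[\Omega^\inn]\nabla\Omega^\inn)=0\quad\text{on }\partial B .
\end{gathered}
\end{equation}
Then \eqref{eq:rad} has a solution on $[0,t_0]$ with $\Omega(0)=\Omega^\inn$ and $\|\Omega\|_{\cP^{7/2}}\le K$, and $\sigma[\Omega(t)]$ is a regular solution.
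\end{proposition}

\begin{proof}
Let $\cA=\dv(\kappa_*\nabla)$. We use the following Schauder estimate \cite[Theorem IV.5.2]{LSU}. Suppose that $h\in\cP^{3/2}$, $Z^\inn\in C^{7/2}$, and $Z^\inn=\cA Z^\inn+h(0)=0$ on $\partial B$. Then the Dirichlet problem $\partial_tZ-\cA Z=h$, $Z(0)=Z^\inn$, has a unique solution, and
\begin{equation}\label{eq:schauder}
\|Z\|_{\cP^{7/2}}\le C_0\big(\|h\|_{\cP^{3/2}}+\|Z^\inn\|_{7/2}\big).
\end{equation}
The constant $C_0\ge1$ is uniform for $t_0\le1$, since $h$ can be continued as a constant in time. Radial data give radial solutions.

Equation \eqref{eq:rad} can be written as
\begin{equation}\label{eq:N}
\partial_t\Omega-\cA\Omega=N(\Omega):=\cK[\Omega]\cdot(\Delta\Omega,\cD\Omega).
\end{equation}
Set $K=2C_0(\|\Omega_*\|_{7/2}+1)$, and consider the radial $\Omega$ with $\Omega(0)=\Omega^\inn$ and $\|\Omega\|_{\cP^{7/2}}\le K$. Such a function is Lipschitz in $t$ with values in $C^{3/2}$. It stays in $\cU$ if $\delta_0$ and $t_0$ are small.

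If $h:[0,t_0]\to C^{3/2}$ has Lipschitz constant $\ell$ and $h(0)=0$, then $\|h\|_{\cP^{3/2}}\le C\ell t_0^{1/4}$. Consequently,
\begin{align*}
\|\cK[\Omega]\|_{\cP^{3/2}}&\le C(\delta_0+Kt_0^{1/4}),\\
\|\cK[\Omega_1]-\cK[\Omega_2]\|_{\cP^{3/2}}&\le C(1+K)\,t_0^{1/4}\|\Omega_1-\Omega_2\|_{\cP^{7/2}} .
\end{align*}
By \eqref{eq:D}, the second factor in $N(\Omega)$ is bounded in $\cP^{3/2}$ by $C\|\Omega\|_{\cP^{7/2}}$. The compatibility conditions for the linear problem with $h=N(\Omega)$ are those in \eqref{eq:data}. For small $\delta_0$ and $t_0$, its solution operator therefore maps our set into itself and is a contraction.

By interpolation, the fixed point stays close to $\Omega_*$ in $C^2$. Proposition \ref{prop:manifold} shows that $\sigma[\Omega(t)]$ is a stable cell, and that $\Theta$ and $\Psi$ are Lipschitz in time.
\end{proof}

The choice $\sigma_*=\sigma^\inn$, $\Omega^\inn=\Omega_*$ proves the existence statement in Theorem \ref{thm:main}(i).

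\subsection{The corrector}
From now on $\sigma$ is an arbitrary regular solution on $[0,T]$. We put $m(t)=\max\sigma(t)$ and assume, as we may, that $M\ge\sup m$. Constants may depend on $\sigma$, $T$ and $M$. Statements involving time derivatives hold for almost every $t$.

\begin{lemma}\label{lem:S}
The function $S$ has a Lipschitz extension to $[0,T]\times[-M,M]$, such that $S'$ is continuous, $S'\ge c_0>0$, and
\begin{equation}\label{eq:Sbound}
|S'(t,s)-S'(t,\sigma)|+|\partial_tS(t,s)-(\partial_tS)(t,\sigma)|\le CW\,|s-\sigma|
\end{equation}
for $|s|\le M$, where $W=(m-\sigma)^{-1/4}$. Moreover, $\|W\|+\|W\nabla\sigma\|_{L^\infty}\le C$.
\end{lemma}

\begin{proof}
Differentiating $S(t,\Omega)=\Psi$, we find
\[
S'(t,\Omega)=\cD\Psi/\cD\Omega,\qquad(\partial_tS)(t,\Omega)=\partial_t\Psi-S'(t,\Omega)\,\partial_t\Omega .
\]
Both functions are bounded in $C^{3/2}_\rad$. Since $m-\Omega$ is comparable to $|y|^2$, the last bound in \eqref{eq:D} gives
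\[
|S''|+|\partial_tS'|\le C(m-s)^{-1/4},\qquad0\le s<m .
\]
Extend $S(t,\cdot)$ by the rules $S(t,-s)=-S(t,s)$ and $S(t,s+2m)=S(t,s)+2S(t,m)$. This amounts to odd reflection at the points of the graph above $m\mathbb Z$. The functions $S'$ and $\partial_tS$ remain continuous in $s$. As $m$ is Lipschitz, their $s$-derivatives are bounded on $[-M,M]$ by $C\,{\rm dist}(s,m+2m\mathbb Z)^{-1/4}$. The mean of this weight over any interval with an endpoint $s_0\in[0,m)$ is at most $C(m-s_0)^{-1/4}$, which proves \eqref{eq:Sbound}. Finally, $W\circ\Theta\le C|y|^{-1/2}$ and $|\nabla\sigma|\circ\Theta\le C|y|$.
\end{proof}

\begin{lemma}\label{lem:xi}
Equation \eqref{eq:xi} has a solution $\xi$ that vanishes on $\partial D$ and satisfies
\[
\|\xi(t)\|_{C^1(\overline D)}+\|\partial_t\xi(t)\|_{H^{-1}(D)}\le C .
\]
\end{lemma}

\begin{proof}
Let $r$ be as in \eqref{eq:order1}, and put $b=\dv(Jg^{-1}\nabla\Omega)$. Then
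\[
\tilde r=b-J\big(\partial_t\Omega-\nabla\Omega\cdot(\nabla\Theta)^{-1}\partial_t\Theta\big).
\]
By \eqref{eq:Lap}, both $b$ and $\tilde r$ are bounded in $C^{3/2}$, and \eqref{eq:av} says that $\langle\tilde r\rangle=0$. On $\partial D$ we have $\partial_t\sigma=0$, so that $r=F''(0)|\nabla\psi|^2$ there by \eqref{eq:Dsigma}. As the average of $r$ vanishes, $F''(0)=0$ and $r|_{\partial D}=0$. Define
\[
\xi\circ\Theta=\partial_\theta^{-1}\tilde r/\cD\Omega .
\]
Since $J\,\{\xi,\sigma\}\circ\Theta=\cD\Omega\ \partial_\theta(\xi\circ\Theta)$, this solves \eqref{eq:xi}. It is bounded in $C^1$ and vanishes on the boundary.

It remains to estimate the dependence on time. For $f\in L^2(B)$, let $e=\cR_tf$ be the unique function with $\langle e\rangle=0$ for which $k=f-\tilde L_te$ is radial. The operators $\tilde L_t$ are continuous in norm, hence uniformly coercive on $\{\langle e\rangle=0\}$. Thus $\cR_t$ is symmetric and uniformly bounded on $L^2$. The formulas
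\[
e=\frac{f+G_\Theta e-k}a,\qquad k=\frac{\langle(f+G_\Theta e)/a\rangle}{\langle1/a\rangle}
\]
show that it is bounded on $H_0^1$ as well, because $a$ is bounded in $C^1$. By duality, $\cR_t$ is uniformly bounded in the $H^{-1}$ norm. So is $\tilde L_t$.

Differentiating $G\sigma=S(t,\sigma)$ in time gives
\begin{equation}\label{eq:Lst}
L\,\partial_t\sigma=-(\partial_tS)(t,\sigma),
\end{equation}
which is a function of $\sigma$. In the chart, this says that $\tilde L_t(b-\tilde r)$ is radial. For two times $t,t'$ we deduce
\[
\tilde r(t)-\tilde r(t')=\cR_t\Big[\tilde L_t\big(b(t)-b(t')\big)+(\tilde L_t-\tilde L_{t'})\big(b(t')-\tilde r(t')\big)\Big].
\]
Now $Jg^{-1}\nabla\Omega$ is Lipschitz in $t$ with values in $L^\infty$, so $b$ is Lipschitz with values in $H^{-1}$. By the last bound in \eqref{eq:D}, the functions $1/\cD\Omega$ and $a$ are Lipschitz in $t$ with values in $L^2$. The operator $G_\Theta$ is Lipschitz in $t$ in the operator norm on $L^2$. Since $b-\tilde r$ is bounded, we obtain $\|\tilde r(t)-\tilde r(t')\|_{H^{-1}}\le C|t-t'|$.

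The same bound follows for $\xi\circ\Theta$, because $1/\cD\Omega$ is bounded in $C^1$ and $\tilde r$ is bounded. It carries over to $\xi$, since $\Theta$ is Lipschitz in $t$ with values in $C^2$ and $\xi$ is bounded in $C^1$.
\end{proof}

\section{Nonlinear stability on the viscous time scale}\label{sec:stab}

\subsection{Preliminaries}
For $\|\omega^\inn\|_{L^\infty}\le M$, it is classical (cf. \cite{Li,Bar}) that \eqref{eq:NS} has a unique solution $\omega=\omega^\nu$ in $C([0,T];L^2)\cap L^2(0,T;H^1_0)$. It is smooth for $t>0$, and the maximum principle and the enstrophy identity give
\begin{equation}\label{eq:basic}
|\omega|\le M,\qquad\|\omega(t)\|\le e^{-\lambda_1t}\|\omega^\inn\|,\qquad2\int_0^\infty\|\nabla\omega\|^2dt\le\|\omega^\inn\|^2 .
\end{equation}
Put $\Phi(t,s)=\int_0^sS(t,s')\,ds'$. With $\eta=\omega-\sigma(t)$, we define Arnold's functional and the Casimir differences by
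\begin{align*}
H&=\int_D\Big(\Phi(t,\omega)-\Phi(t,\sigma)-S(t,\sigma)\eta-\tfrac12\eta\,G\eta\Big)dx,\\
I_j&=\frac1{j+1}\int_D(\omega^{j+1}-\sigma^{j+1})\,dx,\qquad j\ge1 .
\end{align*}
Clearly $|H|\le C\|\eta\|^2$ and $I_j=\int\sigma^j\eta+O(\|\eta\|^2)$. Although $H$ may be indefinite, finitely many $I_j$ restore coercivity.

\begin{lemma}\label{lem:coercive}
There is an integer $n$ such that for all $t\in[0,T]$ and all functions $\omega$ with $|\omega|\le M$ and $\|\eta\|\le1/n$,
\[
H+n\sum_{j=1}^nI_j^2\ge\frac1n\|\eta\|^2 .
\]
\end{lemma}

\begin{proof}
Otherwise, for each $n$ there is a counterexample $(t_n,\omega_n)$ with $0<\|\eta_n\|\le1/n$. Along a subsequence, $t_n\to t$ and $e_n=\eta_n/\|\eta_n\|$ converges weakly to some $e$. Since $H\ge-C\|\eta_n\|^2$, we have $I_j/\|\eta_n\|\to0$ for each $j$. Hence $\int\sigma(t)^je=0$ for all $j\ge1$, and $P_{\sigma(t)}e=0$ by the Weierstrass theorem. Next,
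\[
\frac{2H}{\|\eta_n\|^2}=\int_D\big(a_ne_n^2-e_nGe_n\big)dx,\qquad a_n=2\int_0^1(1-s)\,S'\big(t_n,\sigma(t_n)+s\eta_n\big)\,ds .
\]
Here $c_0\le a_n\le C$, and $a_n\to S'(t,\sigma(t))$ in measure. Writing $e_n=e+(e_n-e)$ and using the compactness of $G$, we get
\[
0\ge\liminf_{n\to\infty}\frac{2H}{\|\eta_n\|^2}\ge Q(e)+c_0(1-\|e\|^2).
\]
By \eqref{eq:Q}, the right hand side is positive whether or not $e=0$. This is a contradiction.
\end{proof}

\subsection{The error estimate}
We now let $\omega$ be the solution of \eqref{eq:NS}. By \eqref{eq:lin}, the error satisfies
\begin{equation}\label{eq:eta}
\partial_t\eta=\Delta\eta+r-\frac1\nu\{\sigma,L\eta\}-\frac1\nu\{G\eta,\eta\},\qquad\eta|_{\partial D}=0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}{\rm(ii)}]
We omit the argument $t$ of $S$ and $\Phi$, and indicate their partial time derivatives by a subscript.

\emph{Step 1: Arnold's functional.} Let
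\[
Y=S(\omega)-S(\sigma)-G\eta=S(\omega)-G\omega .
\]
This function vanishes on $\partial D$. Direct differentiation gives
\[
\frac{dH}{dt}=\int\big(\Phi_t(\omega)-\Phi_t(\sigma)-S_t(\sigma)\eta\big)+\int Y\,\partial_t\omega-\int L\eta\ \partial_t\sigma .
\]
The second expression for $Y$ shows that $\int Y\{G\omega,\omega\}=0$, so the singular term of \eqref{eq:NS} drops out. With $\partial_t\sigma=\Delta\sigma-r$ we obtain
\[
\frac{dH}{dt}=\int\big(\Phi_t(\omega)-\Phi_t(\sigma)-S_t(\sigma)\eta\big)+\int(Y-L\eta)\Delta\sigma+\int Y\Delta\eta+\int rL\eta .
\]
By \eqref{eq:Sbound} and the boundedness of $\Delta\sigma$, the first two integrands are at most $CW\eta^2$ in modulus. Ladyzhenskaya's inequality gives
\[
\int W\eta^2\le\|W\|\,\|\eta\|_{L^4}^2\le C\|\eta\|\,\|\nabla\eta\| .
\]
The third integral equals
\[
-\int S'(\omega)|\nabla\eta|^2-\int\big(S'(\omega)-S'(\sigma)\big)\nabla\sigma\cdot\nabla\eta+\|\eta\|^2 .
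\]
Using \eqref{eq:Sbound} again, the bound on $W\nabla\sigma$, and Poincar\'e's inequality, we arrive at
\begin{equation}\label{eq:dH}
\frac{dH}{dt}\le-c_0\|\nabla\eta\|^2+C\|\eta\|\,\|\nabla\eta\|+\int rL\eta .
\end{equation}

\emph{Step 2: the corrector.} The last term in \eqref{eq:dH} is linear in $\eta$ and is not small. To remove it, we test \eqref{eq:eta} with $\nu\xi$, which is allowed by Lemma \ref{lem:xi}. Since $r=\{\xi,\sigma\}$, we have $\int\xi r=0$ and $\int\xi\{\sigma,L\eta\}=\int rL\eta$. Thus
\[
\nu\frac d{dt}\int\xi\eta=-\int rL\eta-\int\xi\{G\eta,\eta\}-\nu\int\nabla\xi\cdot\nabla\eta+\nu\,(\partial_t\xi,\eta)_{H^{-1},H_0^1}.
\]
Lemma \ref{lem:xi} and the bound $\|\nabla G\eta\|\le C\|\eta\|$ yield
\begin{equation}\label{eq:dxi}
\nu\frac d{dt}\int\xi\eta\le-\int rL\eta+C(\|\eta\|+\nu)\|\nabla\eta\| .
\end{equation}

\emph{Step 3: the Casimirs.} By \eqref{eq:av} we have $\int\sigma^jr=0$. Therefore
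\[
\frac{dI_j}{dt}=-j\int\big(\omega^{j-1}|\nabla\omega|^2-\sigma^{j-1}|\nabla\sigma|^2\big),
\]
which is bounded by $C(\|\nabla\eta\|+\|\nabla\eta\|^2)$ for $j\le n$. As $|I_j|\le C\|\eta\|$, it follows that
\begin{equation}\label{eq:dI}
\frac d{dt}I_j^2\le C\|\eta\|\big(\|\nabla\eta\|+\|\nabla\eta\|^2\big).
\end{equation}

\emph{Step 4: conclusion.} With $n$ from Lemma \ref{lem:coercive} and a large constant $C_1$, set
\[
E=H+n\sum_{j=1}^nI_j^2+\nu\int\xi\eta+C_1\nu^2 .
\]
This is the nonlinear version of \eqref{eq:heur}. For $\|\eta\|\le1/n$, it is bounded above and below by positive multiples of $\|\eta\|^2+\nu^2$. When we add \eqref{eq:dH}, \eqref{eq:dxi} and \eqref{eq:dI}, the two linear terms cancel. Hence there is $\delta\in(0,1/n]$, independent of $\nu$, such that
\[
\frac{dE}{dt}+\frac{c_0}2\|\nabla\eta\|^2\le CE\qquad\text{as long as }\|\eta\|\le\delta .
\]
On any such interval $[0,t]$, Gronwall's lemma gives
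\[
\|\eta(t)\|^2+\int_0^t\|\nabla\eta\|^2ds\le C_2\big(\|\eta(0)\|^2+\nu^2\big).
\]
We may assume $C_2\ge1$. If the right hand side is less than $\delta^2$, then by continuity the estimate holds on all of $[0,T]$. Otherwise $\|\eta(0)\|+\nu$ is bounded below by a fixed positive number, and the assertion follows from \eqref{eq:basic}.
\end{proof}

Two regular solutions with the same initial value are limits of the same family $\omega^\nu$, so they coincide. This completes the proof of Theorem \ref{thm:main}(i).

\section{Optimality and extensions}\label{sec:ext}

\subsection{Optimality of the rate}

\begin{proof}[Proof of Theorem \ref{thm:main}{\rm(iii)}]
Test \eqref{eq:eta} with a fixed $\vartheta\in C_c^\infty((0,T)\times D)$, and move all derivatives off $\eta$ and $L\eta$. Since $\eta$ is bounded, this gives
\[
\Big|\iint r\,\vartheta\,dx\,dt\Big|\le\frac{C_\vartheta}\nu\sup_{0\le t\le T}\|\eta(t)\| .
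\]
It therefore suffices to show that $r$ does not vanish identically.

Suppose that it does. Then $\partial_t\sigma=\Delta\sigma$, and \eqref{eq:Lst} shows that $S'(\sigma)\Delta\sigma+\sigma$ is a function of $\sigma$. By \eqref{eq:Dsigma}, the product $F''(\psi)|\nabla\psi|^2$ is constant on streamlines, for almost every $t$.

If $F''\equiv0$ for almost every $t$, then $\sigma(t)$ is a positive eigenfunction, and $\sigma(0)$ is a multiple of $\varphi_1$. Otherwise there are a time and an annular region in which both $|\nabla\psi|$ and $\Delta\psi$ are functions of $\psi$. In this region the streamlines are parallel curves of constant curvature, that is, concentric circles. The angular derivative of $\psi$ about their center solves $\Delta w+F'(\psi)w=0$ in $D$ and vanishes on an open set. By unique continuation it vanishes everywhere, so $D$ is a disk. Both alternatives are excluded.
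\end{proof}

\subsection{Convergence for all times}
We now take $\sigma_*=\varphi_1$. Since $e^{-\lambda_1t}\varphi_1$ solves \eqref{eq:av}, we have $\cA\Omega_*=-\lambda_1\Omega_*$. The initial data in Corollary \ref{cor:global} are the cells $\sigma[\Omega^\inn]$, where $\Omega^\inn$ is close to $\Omega_*$ in $C^{7/2}$ and satisfies the boundary conditions in \eqref{eq:data}. The second of these is a single scalar equation, which can be solved for the second derivative of $\Omega^\inn$ at the boundary. Hence the family is infinite-dimensional.

\begin{proof}[Proof of Corollary \ref{cor:global}]
We use the Dirichlet quotient $\Lambda=\|\sigma\|^2/\int\sigma G\sigma$, familiar from the Navier--Stokes equations \cite{CFKM}. Both $\sigma$ and $G\sigma$ are constant on streamlines, so \eqref{eq:av} implies
\[
\frac d{dt}\|\sigma\|^2=-2\|\nabla\sigma\|^2,\qquad\frac d{dt}\int\sigma G\sigma=-2\|\sigma\|^2 .
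\]
Since $\|\sigma\|^4\le\|\nabla\sigma\|^2\int\sigma G\sigma$, the quotient $\Lambda$ is nonincreasing.

Let $\mathcal O_\delta$ be the set of $\Omega^\inn$ that satisfy \eqref{eq:data}, $\|\Omega^\inn\|=1$, and $\Lambda(\sigma[\Omega^\inn])\le\lambda_1+\delta^2$. We claim that for small $\delta$, the solution of Proposition \ref{prop:exist} with data in $\mathcal O_\delta$ satisfies $\Omega(t_0)/\|\Omega(t_0)\|\in\mathcal O_\delta$.

On $[0,t_0]$ we have $\lambda_1\le\Lambda\le\lambda_1+\delta^2$. As $\lambda_1$ is simple and $\sigma>0$, the function $\sigma/\|\sigma\|$ lies within $C\delta$ of $\varphi_1$ in $L^2$. Moreover $\frac d{dt}\log\int\sigma G\sigma=-2\Lambda$, whence $\|\sigma(t)\|=e^{-\lambda_1t}+O(\delta^2)$. Rearrangement is a contraction in $L^2$, so
\[
Z:=\Omega-e^{-\lambda_1t}\Omega_*\quad\text{satisfies}\quad\sup_{0\le t\le t_0}\|Z(t)\|\le C\delta .
\]
Also, $Z$ is bounded in $\cP^{7/2}$. By interpolation, $Z\to0$ in $\cP^{3/2}$ as $\delta\to0$, uniformly with respect to the data. It follows that $\cK[\Omega]=\cK[\Omega_*+e^{\lambda_1t}Z]$ tends to zero in $C^{3/2}$, uniformly in $t$. Its Lipschitz constant in time stays bounded, so $N(\Omega)\to0$ in $\cP^{3/2}$. By \eqref{eq:N},
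\[
(\partial_t-\cA)(tZ)=Z+tN(\Omega),
\]
with vanishing initial and boundary values. The right hand side vanishes on $\partial B$ at $t=0$. Hence \eqref{eq:schauder} applies and gives $\|Z(t_0)\|_{7/2}\to0$. The boundary conditions in \eqref{eq:data} hold at $t_0$ by \eqref{eq:rad}, and the claim follows.

Equation \eqref{eq:rad} is invariant under multiplication by positive constants. We can therefore restart at $t_0,2t_0,\dots$, and we obtain a solution that is regular on every compact interval. After normalization, all admissible data sufficiently close to $\Omega_*$ in $C^{7/2}$ lie in $\mathcal O_\delta$.

Finally, $\|\sigma(t)\|\le e^{-\lambda_1t}\|\sigma^\inn\|$. Using Theorem \ref{thm:main}(ii) on $[0,T]$ and \eqref{eq:basic} for $t\ge T$, we find
\[
\limsup_{\nu\to0}\ \sup_{t\ge0}\|\omega^\nu(t)-\sigma(t)\|\le2e^{-\lambda_1T}\|\sigma^\inn\| .
\]
Letting $T\to\infty$ finishes the proof.
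\end{proof}

\subsection{Remarks on related cases}
For data far from the multiples of $\varphi_1$, Theorem \ref{thm:main}(ii) applies for as long as the averaged solution remains regular. We do not know whether it can lose stability or develop a second critical point in finite time. Flows with several cells are not covered, because the period of revolution diverges at a separatrix and the vorticity need not be a single function of $\psi$. The no-slip boundary condition, which creates a strong boundary layer, also remains open.

\end{document}
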